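\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{example}[subsubsection]{Example}
\newtheorem{question}[subsubsection]{Question}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\TC}{\mathbf{TC}}
\newcommand{\UnEn}{\mathbf{UnEn}}
\newcommand{\Young}{\mathbf{Young}}
\newcommand{\SYoung}{\mathbf{SYoung}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
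\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\mF}{\mathbb{F}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Rep}{\operatorname{\mathsf{Rep}}}
\newcommand{\Proj}{\operatorname{\mathsf{Proj}}}
\newcommand{\Vecc}{\mathsf{Vec}}
\newcommand{\Ver}{\mathsf{Ver}}
\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Unentangled representations and tensor categories]{Every unentangled representation of the symmetric group appears in a tensor category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which modular representations of symmetric groups arise from the braiding in symmetric tensor categories. They are exactly the unentangled ones, whose restrictions to Young subgroups are direct sums of exterior tensor products. This answers a question of Coulembier and turns his description of universal polynomial functors into a classification. The tensor categories that realise these representations are hearts of t-structures on rigid categories which we build one generator at a time. We also prove Coulembier's conjecture on signed Young modules in Frobenius-exact categories.
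\end{abstract}

\maketitle

\section*{Introduction}

Let $\bk$ be an algebraically closed field of characteristic $p>0$, and let $X$ be an object of a (symmetric) tensor category $\cC$ over $\bk$. For any faithful exact linear functor $\Omega:\cC\to\Vecc$, the braiding makes $\Omega(X^{\otimes d})$ a representation of $S_d$. Following \cite{Co}, we write $\bB^d_X\subset\Rep S_d$ for the category of direct summands of its multiples. Summing over all $X\in\cC$ gives $\bB^d[\cC]$, and summing further over all $\cC$ gives $\TC^d$.

The main theorem of \cite{Co}, Theorem~9.1.1, describes the category $\Pol^d_{\bk}$ of universal polynomial functors of degree $d$ by an equivalence
\[
\Pol^d_{\bk}\;\simeq\;\mathrm{mod}(\TC^d).
\]
The right-hand side consists of the linear functors $\TC^d\to\Vecc$ that are subquotients of multiples of the forgetful functor. The category $\TC^d$ itself is left undetermined, and the purpose of this paper is to determine it.

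One constraint is known. A representation of $S_d$ is \emph{unentangled} if its restriction to every Young subgroup is a direct summand of an exterior tensor product. These representations form a category $\UnEn^d$, and $\TC^d\subset\UnEn^d$ by \cite[Theorem~3.1.3(5)]{Co}. Whether equality holds is \cite[Question~3.1.8(1)]{Co}.

Lower bounds have so far come from the Verlinde categories $\Ver_{p^n}$ of \cite{BEO}. The system $\bB[\Ver_p]$ is computed in \cite{Co}, along with some examples in degree $4$ for $p=2$. The simple polynomial functors for $\Ver_4^+$ are classified by Coulembier and Hu \cite{CH}. By the recent proofs \cite{CF,OAI} of the finite case of the Benson--Etingof--Ostrik conjecture, finite tensor categories give nothing outside $\bB[\Ver_{p^\infty}]$.

\subsection*{Representations appearing in tensor categories}
We show that there is no further constraint, in any degree and any characteristic.

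\begin{thmA}
\begin{enumerate}
\item We have $\TC=\UnEn$. Moreover, there is a single tensor category $\cU$ over $\bk$ with $\bB[\cU]=\UnEn$.
\item An inductive system is contained in $\bB_X$, for some object $X$ in some tensor category, if and only if it is unentangled and has finitely many indecomposables in each degree.
\end{enumerate}
\end{thmA}

\subsection*{Polynomial functors}
For an indecomposable $S_d$-representation $M$, let $D_M$ be the universal polynomial functor attached to $M$ in \cite[\S9.3]{Co}. An object $X$ is \emph{$d$-discerning} if $\bB_X^d=\TC^d$. By \cite[Theorem~9.1.1(2)]{Co}, this holds precisely when evaluation at $X$ identifies $\Pol^d_{\bk}$ with the degree $d$ polynomial representations of $\mathrm{GL}_X$.

\begin{thmB}
\begin{enumerate}
\item We have $\Pol^d_{\bk}\simeq\mathrm{mod}(\UnEn^d)$. The functor $D_M$ is non-zero if and only if $M$ is unentangled, and these $D_M$ are the simple objects.
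\item For all $d$, the category $\mathrm{SPol}^d_\circ\,\cU$ of strict polynomial functors on $\cU$ is equivalent to $\cU\boxtimes\Pol^d_{\bk}$.
\item If $d<p^2$, then $\Pol^d_{\bk}$ has finitely many simple objects and a $d$-discerning object exists. If $d\ge p^2$, then $\Pol^d_{\bk}$ has $|\bk|$ simple objects and no $d$-discerning object exists.
\end{enumerate}
\end{thmB}

For instance, every $S_p$-representation is unentangled. So none of the $(p-1)^2$ components of the enhanced Frobenius functor of \cite{CEO} vanishes on $\cU$.

\subsection*{Frobenius-exact categories}
These are much more restricted. The following is \cite[Conjecture~5.3.4]{Co}. Here $\Young$ and $\SYoung$ are the systems of Young modules and signed Young modules.

\begin{thmC}
If $\cC$ is Frobenius-exact and $\bB^p[\cC]\subset\SYoung^p$, then $\bB[\cC]\subset\SYoung$. In particular, for $p=2$ every Frobenius-exact tensor category has $\bB[\cC]=\Young$.
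\end{thmC}

\subsection*{The construction}
Unentangledness says that functors on a family of representations admit an exact tensor product. The difficulty is to supply duals. We therefore start from a triangulated category in which duals exist already, and produce the abelian structure last.

The starting point is the derived category of strict polynomial functors, inside an interpolation of the categories $\Rep\mathrm{GL}_n$. We repeatedly adjoin a generator $N$ with a morphism $N\to L$ to an additive functor $L$, and we declare a \emph{shift} of $N$ to lie in the heart. The shift is what creates new representations, see Example~\ref{ex:first}. Finitely many such steps in each degree realise any prescribed family. Finally, a Mackey formula extends the t-structure from polynomial objects to mixed tensors.

This last step is modelled on the highest weight structure of the abelian envelope of Deligne's category $\Rep\mathrm{GL}_t$, due to Entova-Aizenbud, Hinich and Serganova \cite{EHS}, and on the monoidal Ringel duality of Flake and Gruber \cite{FG}. Our axioms are a derived variant of the symmetric self-adjoint Hopf categories of Gal and Gal \cite{GG}.

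The categories we construct are not of moderate growth. We make no claim about which representations occur under that restriction.

\subsection*{Structure}
Section~\ref{sec:prel} collects background. In Section~\ref{sec:hopf} we introduce Hopf pairs and attach a tensor category to each. Section~\ref{sec:attach} adjoins one generator to a Hopf pair, and Section~\ref{sec:cover} explains how to choose the generators. Theorems~A and~B are proved in Section~\ref{sec:main}. Theorem~C is proved in Section~\ref{sec:frob}, independently of the construction.

\section{Preliminaries}\label{sec:prel}

\subsection{Conventions and notation}

\subsubsection{}
A \textbf{tensor category} is an essentially small $\bk$-linear abelian rigid symmetric monoidal category with objects of finite length and $\End(\unit)=\bk$. Modules and representations are finite dimensional. An \textbf{inductive system} $\bA$ consists of subcategories $\bA^d\subset\Rep S_d$, closed under direct sums and summands, such that $\bA^{d-1}$ is generated in this sense by the restrictions of the modules in $\bA^d$.

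We use from \cite[\S3.1]{Co} that $\bB_X$ is an unentangled inductive system, that it does not depend on $\Omega$, and that it is unchanged when a tensor functor is applied to $X$.

\subsubsection{}\label{sec:unen}
Since $\bk$ is algebraically closed, exterior products of indecomposable modules are indecomposable. Hence an unentangled $S_{a+b}$-module $M$ restricts over $S_a\times S_b$ to a direct sum of modules $M'\boxtimes M''$. Here $M'$ and $M''$ are summands of the restrictions of $M$ to $S_a$ and $S_b$, and they are again unentangled.

\subsection{Directed categories}

\subsubsection{}
A \textbf{stable category} is a small idempotent complete $\bk$-linear stable $\infty$-category \cite{Lu}. Functors between stable categories are exact and $\bk$-linear. We write $\RHom$ for morphism complexes and $\Hom^i$ for their cohomology. The tensor product $\cK\boxtimes\cK'$ of two stable categories is generated by objects $A\boxtimes A'$, whose morphism complexes obey the K\"unneth formula. The heart $\cK^\heartsuit$ of a t-structure is an ordinary abelian category.

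\subsubsection{}\label{sec:dir}
A \textbf{directed category} is a stable category $\cK$ in which every $\bigoplus_i\Hom^i(A,B)$ is finite dimensional, together with a full exceptional collection $E_1,\dots,E_n$. Thus the $E_i$ generate $\cK$, with $\RHom(E_i,E_i)=\bk$ and $\RHom(E_j,E_i)=0$ for $j>i$. We need the following standard facts.

\begin{enumerate}
\item[(D1)] A functor between directed categories has both adjoints \cite{BK}.

\item[(D2)] The objects $E_i[j]$ with $j\ge0$ generate, under extensions, the aisle $\cK^{\le0}$ of a bounded t-structure. The dual exceptional collection generates $\cK^{\ge0}$ in the same way, so $\cK^{\op}$ with the opposite t-structure is directed. See \cite{Be} and \cite[\S1.4]{BBD}.

\item[(D3)] Call $P\in\cK$ \textbf{projective} if $\RHom(P,-)$ is t-exact, and $I\in\cK$ \textbf{injective} if $\RHom(-,I)$ is t-exact. Such objects need not lie in the heart. Successive universal extensions of the $E_i$ give projectives whose sum is a silting object, and the following holds by \cite{AI,KY}.

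The heart is the module category of a finite dimensional algebra. The functor $H^0$ identifies the homotopy category $\Proj\cK$ of projectives with the category of projective modules, and likewise for injectives. Under extensions, $\cK^{\le0}$ is generated by the $P[j]$, and $\cK^{\ge0}$ by the $I[-j]$, for $j\ge0$. Every $A$ lies in a triangle $A'\to A\to A''$ with $A''\in\cK^{\le-1}$ and $A'$ an iterated extension of objects $P[-j]$, $j\ge0$.

\item[(D4)] If $\cK$ and $\cK'$ are directed, so is $\cK\boxtimes\cK'$, with collection $E_i\boxtimes E'_j$. The bifunctor $\boxtimes$ is t-exact. The projectives (injectives) are the direct sums of exterior products of projectives (injectives).

\item[(D5)] By (D3), $\cK$ is the category of perfect modules over a dg algebra in non-positive degrees. Let $\cM$ be the module category of a finite dimensional algebra. Restriction is then an equivalence between the functors $\cK\to D^b(\cM)$ that send projectives into $\cM$ and the ordinary linear functors $\rho:\Proj\cK\to\cM$. Indeed, both are bimodules concentrated in degree zero. We denote the extension of $\rho$ by $\mathbb{L}\rho$. It is right t-exact.
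\end{enumerate}

\subsection{Strict polynomial functors}\label{sec:schur}

\subsubsection{}
Let $\cS^n$ be the bounded derived category of strict polynomial functors of degree $n$ over $\bk$, see \cite{FS}, and set $\cS=\bigoplus_n\cS^n$. Schur algebras are quasi-hereditary \cite{Do}. So the Weyl functors make $\cS^n$ a directed category, and the resulting t-structure is the standard one.

Let $N\in\cS^1$ be the identity functor. The products of divided powers $\Gamma^\lambda N=\Gamma^{\lambda_1}N\otimes\cdots\otimes\Gamma^{\lambda_r}N$ are projective generators, and $\RHom(\Gamma^\lambda N,F)$ is the weight space $F(\bk^r)_\lambda$.

\subsubsection{}\label{sec:R}
The category $\cS$ is a full monoidal subcategory of a \emph{rigid} symmetric monoidal stable category $\cR$. To see this, take a non-principal ultraproduct of the categories of rational representations of the group schemes $\mathrm{GL}_n$ over $\mF_p$, as in \cite{Ha}. It is rigid and $\mF_p$-linear.

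By \cite[\S3]{FS}, the finite spaces $\Hom_{\mathrm{GL}_n}(\Gamma^\lambda\mF_p^n,\Gamma^\mu\mF_p^n)$ agree for large $n$ with the morphism spaces of strict polynomial functors. After extending scalars to $\bk$, we therefore have a rigid category that contains the $\Gamma^\lambda N$ as a full monoidal subcategory. Let $\cR$ be the idempotent completion of its stable category of bounded complexes.

\section{Hopf pairs}\label{sec:hopf}

\subsection{Definition and main result}

\begin{definition}
A \textbf{Hopf pair} $(\cT,\cH)$ is a rigid symmetric monoidal stable category $\cT$ with a full monoidal subcategory $\cH=\bigoplus_{d\ge0}\cH^d$ of the following kind. The $\cH^d$ are mutually orthogonal directed categories with $\cH^a\otimes\cH^b\subset\cH^{a+b}$, and the exceptional collection of $\cH^0$ is $\{\unit\}$. We impose three axioms.
\begin{enumerate}
\item[(H1)] The tensor product $m:\cH\boxtimes\cH\to\cH$ is t-exact.
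\item[(H2)] The left adjoint $\Delta$ of $m$ is monoidal, meaning that the canonical morphisms $\Delta(A\otimes B)\to\Delta A\otimes\Delta B$ are invertible.
\end{enumerate}
For $A\in\cH^d$, the components of $\Delta A$ in bidegrees $(d,0)$ and $(0,d)$ are $A\boxtimes\unit$ and $\unit\boxtimes A$. So (H2) exhibits $A\boxtimes B$ as a direct summand of $\Delta(A\otimes B)$, which gives a natural transformation $\varrho:\id\to\Delta m$.
\begin{enumerate}
\item[(H3)] The transformation $\varrho$ is the unit of an adjunction making $\Delta$ right adjoint to $m$.
\end{enumerate}
An object $L\in\cH^d$, $d>0$, is \textbf{primitive} if $\Delta L=(L\boxtimes\unit)\oplus(\unit\boxtimes L)$.
\end{definition}

The axioms imply that $\Delta$ is t-exact, and that $m$ and $\Delta$ both preserve projectives and injectives. The heart $\cH^\heartsuit$ is a symmetric monoidal abelian category with exact tensor product.

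\begin{example}\label{ex:schur}
The pair $(\cR,\cS)$ is a Hopf pair. Here $\cS\boxtimes\cS$ is the derived category of bifunctors, $m$ is restriction to the diagonal, and $(\Delta F)(V,W)=F(V\oplus W)$. The two adjunctions are the usual sum--diagonal adjunctions.
\end{example}

We prove the following theorem in Section~\ref{sec:proofheart}.

\begin{theorem}\label{thm:heart}
For every Hopf pair $(\cT,\cH)$ there is a tensor category $\cC$ with a fully faithful, exact, symmetric monoidal functor $\cH^\heartsuit\to\cC$.
\end{theorem}

\subsection{The Mackey formula}

\subsubsection{}
Let $m_r$ be the $r$-fold tensor product. Its left and right adjoint is an iterate $\Delta_r$ of $\Delta$. For homogeneous objects of $\cH$, we apply the left adjunction, then (H2), then the right adjunction in each of the $r$ factors. This gives
\begin{equation}\label{eq:mackey}
\RHom\Big(\bigotimes_{i=1}^rA_i,\bigotimes_{j=1}^rA'_j\Big)\;\simeq\;\RHom\big(\Delta_rA_1\boxtimes\cdots\boxtimes\Delta_rA_r,\;\Delta_rA'_1\boxtimes\cdots\boxtimes\Delta_rA'_r\big).
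\end{equation}
The right-hand side is computed in $\cH^{\boxtimes r^2}$. Position $(i,j)$ holds the $j$-th factor of $\Delta_rA_i$ and the $i$-th factor of $\Delta_rA'_j$. From right to left, the isomorphism multiplies all $r^2$ factors and composes with the units $A_i\to m_r\Delta_rA_i$ and the counits $m_r\Delta_rA'_j\to A'_j$.

The complex \eqref{eq:mackey} decomposes according to the matrix $(c_{ij})$ of degrees in the $r^2$ positions. This matrix has row sums $\deg A_i$ and column sums $\deg A'_j$.

\subsubsection{}
For homogeneous $F,G\in\cH$, we call $Z=F\otimes G^*$ a \textbf{mixed object} of \textbf{level} $\deg F+\deg G$. A \textbf{basic object} is a mixed object $B=P\otimes I^*$ with $P$ projective and $I$ injective. The two factors are part of the data. We extend all constructions on basic objects to finite direct sums of their shifts.

By (D4), we can write $\Delta P=\bigoplus P'\boxtimes P''$ with projective factors, and $\Delta I=\bigoplus I'\boxtimes I''$ with injective factors. For $c\ge0$ set
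\[
K_cB\;:=\;\bigoplus_{\deg P'=\deg I'=c}\RHom(P',I')^*\otimes P''\otimes I''^*.
\]
This is a finite sum of shifts of basic objects, whose level is that of $B$ minus $2c$. We have $K_0B=B$.

The \textbf{contraction} $\kappa_c:B\to K_cB$ is composed of the unit components $P\to P'\otimes P''$, the duals of the counit components $I'\otimes I''\to I$, and the tautological morphisms $P'\otimes I'^*\to\RHom(P',I')^*\otimes\unit$.

For basic objects $B_i=P_i\otimes I_i^*$ and a mixed object $Z=F\otimes G^*$, put
\begin{align*}
W(B_1,\dots,B_r;Z)&:=\RHom(B_1\otimes\cdots\otimes B_r,Z)\\
&\phantom{:}=\RHom(P_1\otimes\cdots\otimes P_r\otimes G,\;I_1\otimes\cdots\otimes I_r\otimes F).
\end{align*}
We decompose this by \eqref{eq:mackey}, with $r+1$ factors. Let $W_0(B_1,\dots,B_r;Z)$ be the direct summand where $c_{11}=\dots=c_{rr}=0$.

\begin{lemma}\label{lem:W}
\begin{enumerate}
\item Composition with the morphisms $\kappa_{c_1}\otimes\cdots\otimes\kappa_{c_r}$ gives an isomorphism
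\[
\bigoplus_{c_1,\dots,c_r\ge0}W_0(K_{c_1}B_1,\dots,K_{c_r}B_r;Z)\;\xrightarrow{\sim}\;W(B_1,\dots,B_r;Z).
\]
\item If $Z$ has smaller level than $B=P\otimes I^*$, then $W_0(B;Z)=0$. If the levels are equal, then $f\otimes g\mapsto f\otimes g^*$ identifies $\RHom(P,F)\otimes\RHom(G,I)$ with $W_0(B;Z)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Adjoints compose, so we may split off the factors in the diagonal positions first. That is, $\Delta_{r+1}P_i=\bigoplus P_i'\boxtimes\Delta_rP''_i$ with $P_i'$ in position $(i,i)$, and likewise for $I_i$. The summand of \eqref{eq:mackey} with $c_{ii}=c_i$ for $i\le r$ becomes
\[
\bigoplus\Big(\bigotimes_i\RHom(P_i',I_i')\Big)\otimes W_0(P''_1\otimes I_1''^*,\dots,P''_r\otimes I_r''^*;Z),
\]
which is $W_0(K_{c_1}B_1,\dots,K_{c_r}B_r;Z)$. The description of \eqref{eq:mackey} by units and counits shows that its inclusion is composition with the contractions. This proves (1).

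For (2), the condition $c_{11}=0$ forces $\deg F=\deg P+c_{22}$ and $\deg G=\deg I+c_{22}$. So the level of $Z$ exceeds that of $B$ by $2c_{22}$. When $c_{22}=0$, only the positions $(1,2)$ and $(2,1)$ remain, and they give the stated complex.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:heart}}\label{sec:proofheart}
Let $\cT_\ell\subset\cT$ be the thick subcategory generated by the mixed objects of level at most $\ell$. By (D3) it is generated by basic objects. It is closed under duality.

\begin{lemma}\label{lem:std}
For each basic object $B$ of level $\ell$ there is a morphism $\mathrm{St}(B)\to B$ in $\cT_\ell$ with the following properties.
\begin{enumerate}
\item Its cone is an iterated extension of the objects $\mathrm{St}(K_cB)$, $c>0$, each used once. In particular the cone lies in $\cT_{\ell-1}$.
\item For each mixed object $Z$, the map $W_0(B;Z)\to\RHom(\mathrm{St}(B),Z)$ is an isomorphism. In particular $\RHom(\mathrm{St}(B),\cT_{\ell-1})=0$.
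\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $\ell$. By descending induction on $c\ge1$, we construct $Y_c\to B$ such that
\[
\bigoplus_{e<c}W_0(K_eB;Z)\;\to\;\RHom(Y_c,Z)
\]
is an isomorphism for all mixed $Z$. For $c>\ell/2$ we can take $Y_c=B$, by Lemma~\ref{lem:W}(1).

Suppose $Y_{c+1}$ is given. By Lemma~\ref{lem:W}(2), it is left orthogonal to $\cT_{\ell-2c-1}$, and this subcategory contains the cone of $\mathrm{St}(K_cB)\to K_cB$. So the composite $Y_{c+1}\to B\to K_cB$ lifts to $\mathrm{St}(K_cB)$. By property (2) for $K_cB$, the induced map
\[
\RHom(\mathrm{St}(K_cB),Z)\to\RHom(Y_{c+1},Z)
\]
is the inclusion of the summand $e=c$. Hence the fibre $Y_c$ of the lift has the required property. We set $\mathrm{St}(B)=Y_1$.
\end{proof}

\begin{lemma}\label{lem:triple}
For basic objects $B_1,B_2,B_3$ and $i<0$, we have
\[
\Hom^i(\mathrm{St}(B_1)\otimes\mathrm{St}(B_2)\otimes\mathrm{St}(B_3),\unit)=0.
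\]
\end{lemma}
\begin{proof}
Write $V=\mathrm{St}(B_1)\otimes\mathrm{St}(B_2)\otimes\mathrm{St}(B_3)$, and identify complexes of vector spaces with their cohomology. Let $W=W(B_1,B_2,B_3;\unit)=W_0\oplus W_+$, where $W_+$ is the sum of the terms with $(c_1,c_2,c_3)\neq0$ in Lemma~\ref{lem:W}(1). We show that $W_0\to\RHom(V,\unit)$ is an isomorphism, by induction on the sum of the three levels.

Let $Q$ be the cone of $V\to B_1\otimes B_2\otimes B_3$. It is an iterated extension of the objects $\bigotimes_i\mathrm{St}(K_{c_i}B_i)$ with $(c_1,c_2,c_3)\ne0$. By induction, the total dimension of $\RHom(Q,\unit)$ is at most $\dim W_+$.

On the other hand, the composite $\mathrm{St}(B_i)\to B_i\to K_cB_i$ vanishes for $c>0$, by Lemma~\ref{lem:std}(2). So $W_+$ maps to zero in $\RHom(V,\unit)$, and therefore lies in the image of $\RHom(Q,\unit)\to W$. Comparing dimensions, this map is injective with image $W_+$. The long exact sequence now gives the claim.

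Finally, $W=\RHom(P_1\otimes P_2\otimes P_3,I_1\otimes I_2\otimes I_3)$ vanishes in negative degrees by (H1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:heart}]
By Lemma~\ref{lem:std}, the inclusion $\cT_{\ell-1}\subset\cT_\ell$ has a left adjoint. By duality it also has a right adjoint, so we have a recollement. Morphisms in $\cT_\ell/\cT_{\ell-1}$ out of a basic object $B$ of level $\ell$ are computed by $\RHom(\mathrm{St}(B),-)$. Lemmas~\ref{lem:W}(2) and~\ref{lem:std}(2) therefore give an equivalence
\[
\bigoplus_{a+b=\ell}\cH^a\boxtimes(\cH^b)^{\op}\;\xrightarrow{\sim}\;\cT_\ell/\cT_{\ell-1},\qquad F\boxtimes G\mapsto F\otimes G^*.
\]
The left-hand side is directed. Its projectives are the sums of objects $P\boxtimes I$, and its injectives are the sums of objects $I\boxtimes P$.

By induction on $\ell$, we glue its t-structure with that of $\cT_{\ell-1}$, see \cite[\S1.4]{BBD}. We obtain a bounded t-structure on $\cT_\ell$ whose heart has finite length, and $\cT_{\ell-1}\subset\cT_\ell$ is t-exact. Thus the union $\cT_\infty$ of the $\cT_\ell$ has a bounded t-structure with finite length heart $\cC$. Note that $\cT_\infty$ is closed under tensor products.

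The left and right adjoints of the quotient functor send $B$ to $\mathrm{St}(B)$ and $B^*$ to $\mathrm{St}(B)^*$, respectively. So by (D3), $\cT_\infty^{\le0}$ is generated under extensions by the objects $\mathrm{St}(B)[j]$, and $\cT_\infty^{\ge0}$ by the objects $\mathrm{St}(B)^*[-j]$, for $j\ge0$. In particular, duality exchanges the two.

Lemma~\ref{lem:triple} says that $\mathrm{St}(B_1)\otimes\mathrm{St}(B_2)$ is left orthogonal to $\cT_\infty^{\ge1}$. Hence $\cT_\infty^{\le0}$ is closed under tensor products, and by duality so is $\cT_\infty^{\ge0}$. It follows that $\cC$ is closed under tensor products and duals.

A projective $P\in\cH$ equals $\mathrm{St}(P\otimes\unit^*)$, and an injective $I$ equals $\mathrm{St}(\unit\otimes I^*)^*$. So $\cH\subset\cT_\infty$ is t-exact. In particular $\unit\in\cC$, and $\End(\unit)=\bk$. Thus $\cC$ is a tensor category containing $\cH^\heartsuit$ as required.
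\end{proof}

\section{Attaching a generator}\label{sec:attach}

\subsection{Main result}

\begin{prop}\label{prop:attach}
Let $(\cT_0,\cH_0)$ be a Hopf pair, let $L\in\cH_0^d$ be a primitive object in the heart, and let $s\in\mathbb{Z}$. There is a Hopf pair $(\cT,\cH)$ with a symmetric monoidal functor $\cT_0\to\cT$ that embeds $\cH_0$ fully faithfully in $\cH$, preserving degrees, such that:
\begin{enumerate}
\item $\cH^e=\cH_0^e$ as directed categories, for $e<d$;
\item the exceptional collection of $\cH^d$ consists of one new object $E$ followed by the collection of $\cH_0^d$;
\item there is a morphism $\phi:E\to L[-s]$ that induces isomorphisms $\RHom(L[-s],A)\simeq\RHom(E,A)$ for all $A\in\cH_0^d$.
\end{enumerate}
\end{prop}

\subsection{The construction and the proof}

\subsubsection{}
Set $\cT_1=\cT_0\boxtimes\cR$ and $\cH_1=\cH_0\boxtimes\cS$, where we now place $\cS^n$ in degree $dn$. We call $n$ the \emph{$N$-degree}. The axioms are preserved by $\boxtimes$, so $(\cT_1,\cH_1)$ is a Hopf pair. We regard $\cT_0$ and $\cR$ as subcategories of $\cT_1$.

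Let $\cH_0^*\subset\cT_0$ consist of the duals of objects in $\cH_0$, with the t-structure of $\cH_0^{\op}$. The heart of $\cH_0^*\boxtimes\cS$ is an ordinary symmetric monoidal category with exact tensor product. In this heart we form the symmetric powers
\[
\cO_n:=\Sym^n(L^*\otimes N),
\]
which constitute a graded commutative algebra. The inclusion of the heart into $\cT_1$ is symmetric monoidal, so $\cO=\bigoplus_n\cO_n$ is a commutative algebra in the ind-completion of $\cT_1$.

Let $\cT$ be the category of compact $\cO$-modules, and let $\iota=\cO\otimes-:\cT_1\to\cT$. This functor is symmetric monoidal and its image generates $\cT$, so $\cT$ is rigid. We have
\[
\RHom(\iota A,\iota B)=\bigoplus_n\RHom(A,\cO_n\otimes B).
\]
Let $\cH\subset\cT$ be the thick subcategory generated by $\iota\cH_1$.

For an object $Y$ of $\cH_1^\heartsuit$, let $\Gamma^nY\subset Y^{\otimes n}$ be the subobject of $S_n$-invariants, and let $\Gamma^\lambda Y=\bigotimes_i\Gamma^{\lambda_i}Y$. Then $\Gamma^\lambda(N\oplus L)=\bigoplus_{\mu+\nu=\lambda}\Gamma^\mu N\otimes\Gamma^\nu L$.

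\begin{lemma}\label{lem:T}
The functor $\iota:\cH_1\to\cH$ has a left adjoint $\iota^L$, which is monoidal. The functor $T=\iota^L\iota$ satisfies
\[
T(A_0\otimes\Gamma^\lambda N)=A_0\otimes\Gamma^\lambda(N\oplus L)\qquad\text{for }A_0\in\cH_0.
\]
It sends the inclusion $\Gamma^nN\to N^{\otimes n}$ to the inclusion $\Gamma^n(N\oplus L)\to(N\oplus L)^{\otimes n}$.
\end{lemma}
\begin{proof}
Evaluating the factor $\cS$ at $\bk^r$ is a t-exact symmetric monoidal functor $\cH_0^*\boxtimes\cS\to\cH_0^*$. It sends $\cO$ to the algebra $\Sym(L^*)^{\otimes r}$, whose weight space of weight $\nu$ is $(\Gamma^\nu L)^*$. For $B_0\in\cH_0$ and $F\in\cS$, we thus find
\begin{align*}
\RHom(\iota(A_0\otimes\Gamma^\lambda N),\iota(B_0\otimes F))&\simeq\bigoplus_{\mu+\nu=\lambda}\RHom(A_0,(\Gamma^\nu L)^*\otimes B_0)\otimes F(\bk^r)_\mu\\
&\simeq\RHom(A_0\otimes\Gamma^\lambda(N\oplus L),B_0\otimes F).
\end{align*}
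Let $\upsilon_n:\iota\Gamma^nN\to\iota\Gamma^n(N\oplus L)$ be the morphism that corresponds to the identity, in the case $r=1$ and $A_0=\unit$. On weight spaces, it is the sum over $b\le n$ of the coevaluations of $\Gamma^bL$. Since evaluation at $\bk^r$ is monoidal, the displayed isomorphism is, from right to left,
\[
g\;\mapsto\;\iota(g)\circ(\id_{A_0}\otimes\upsilon_{\lambda_1}\otimes\cdots\otimes\upsilon_{\lambda_r}).
\]
So $\iota^L$ is defined on the generators $\iota(A_0\otimes\Gamma^\lambda N)$, with these tensor products as units, and hence on all of $\cH$. A tensor product of two such units is again one, so $\iota^L$ is monoidal.

Finally, the multiplication $(L^*)^{\otimes b}\to\Sym^b(L^*)$ is dual to the inclusion $\Gamma^bL\to L^{\otimes b}$. Hence $\upsilon_n$ is the restriction of $\upsilon_1^{\otimes n}$, which is the last claim.
\end{proof}

\subsubsection{}\label{sec:shift}
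For a generator $A$ of $\cH_1$, the object $TA$ is the direct sum of $A$ and of terms with the same degree and smaller $N$-degree. So $\cH$ is graded by mutually orthogonal subcategories with finite dimensional morphism spaces. Moreover, $\iota$ is fully faithful in each fixed $N$-degree, and $\RHom(\iota A,\iota B)=0$ if $A$ has smaller $N$-degree than $B$.

Now shift each member of $N$-degree $n$ in the exceptional collections of $\cH_1$ by $[-sn]$. We call the resulting t-structure on $\cH_1$ the \emph{shifted} one. The functors $m$ and $\Delta$ of $\cH_1$ preserve the total $N$-degree, so they are t-exact for the shifted t-structure too.

The images under $\iota$ of the shifted collections, ordered by decreasing $N$-degree, are full exceptional collections. We use them to make each $\cH^e$ a directed category. Then (1)--(3) in Proposition~\ref{prop:attach} hold, with $E=\iota N[-s]$ and with $\phi$ the shift of the second component of $\upsilon_1$. By (D1), the tensor product of $\cH$ has a left adjoint $\Delta$.

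\begin{lemma}\label{lem:beta}
The canonical transformation $\beta:\Delta\iota\to(\iota\boxtimes\iota)\Delta$ is an isomorphism.
\end{lemma}
\begin{proof}
The functor $\iota^L\boxtimes\iota^L$ is conservative, since the image of its right adjoint generates. Taking left adjoints in $m(\iota\boxtimes\iota)\simeq\iota m$ gives $(\iota^L\boxtimes\iota^L)\Delta\simeq\Delta\iota^L$. So it suffices to show that the induced transformation
\[
\alpha:\Delta T\to(T\boxtimes T)\Delta
\]
of functors on $\cH_1$ is invertible. This is a monoidal transformation between monoidal functors. It is thus enough to treat the objects of $\cH_0$ and the objects $\Gamma^nN$.

On $\cH_0$ the counit $T\to\id$ is invertible, and $\Delta\cH_0\subset\cH_0\boxtimes\cH_0$. So $\alpha$ is invertible there. The morphism $\alpha_N$ is the identity in bidegrees $(d,0)$ and $(0,d)$. In all other bidegrees its source and target vanish, because $L$ is primitive. So $\alpha$ is invertible on $N$, and hence on $N^{\otimes n}$.

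For $\Gamma^nN$ we use the \emph{unshifted} t-structure of $\cH_1$. The functor $\Delta$ is exact and symmetric monoidal on the heart, so it commutes with $\Gamma^n$. By Lemma~\ref{lem:T} and primitivity of $L$, the source and target of $\alpha_{\Gamma^nN}$ are both isomorphic to the finite length object
\[
\bigoplus_{a+b=n}\Gamma^a(N\oplus L)\boxtimes\Gamma^b(N\oplus L)
\]
of the heart. Lemma~\ref{lem:T} also shows that $\Delta T$ sends $\Gamma^nN\to N^{\otimes n}$ to a monomorphism. By naturality of $\alpha$, it follows that $\alpha_{\Gamma^nN}$ is a monomorphism, and therefore an isomorphism.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:attach}]
It remains to verify the axioms for $\cH$. The transformation $\beta$ is compatible with the oplax monoidal structures. So (H2) holds on the generators $\iota A$, and hence everywhere.

The aisle $\cH^{\le0}$ is generated by the image of the shifted aisle of $\cH_1$. Hence $m$ is right t-exact. By Lemma~\ref{lem:beta} so is $\Delta$, and therefore its right adjoint $m$ is left t-exact. This proves (H1).

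For (H3), we must show that $\theta:f\mapsto\Delta(f)\circ\varrho$ is an isomorphism
\[
\RHom(m\iota Y,\iota Z)\to\RHom(\iota Y,\Delta\iota Z),\qquad Y\in\cH_1\boxtimes\cH_1,\; Z\in\cH_1.
\]
Here we abbreviate $\iota\boxtimes\iota$ to $\iota$ and $T\boxtimes T$ to $T$. Let $\upsilon:\iota Y\to\iota TY$ be the unit. As $\iota^L$ is monoidal, the source of $\theta$ is identified with $\RHom(mTY,Z)$ by $g\mapsto\iota(g)\circ m(\upsilon)$. By Lemma~\ref{lem:beta}, the target is identified with $\RHom(TY,\Delta Z)$ by $h\mapsto\iota(h)\circ\upsilon$.

Since $\varrho$ is natural and compatible with $\beta$, we have
\[
\theta(\iota(g)\circ m(\upsilon))=\Delta\iota(g)\circ\varrho\circ\upsilon=\iota(\Delta(g)\circ\varrho)\circ\upsilon.
\]
So $\theta$ is identified with the corresponding map for $\cH_1$, which is an isomorphism.
\end{proof}

\section{Covering a monoidal category}\label{sec:cover}

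\subsection{Main result}
Let $\cM=\bigoplus_{d\ge0}\cM^d$ be a graded $\bk$-linear abelian symmetric monoidal category whose tensor product is exact in each variable. Assume that $\cM^0=\Vecc$, and that each $\cM^d$ is the module category of a finite dimensional algebra $\Lambda_d$.

\begin{theorem}\label{thm:cover}
For every $Y\in\cM^1$ there are a Hopf pair $(\cT,\cH)$, an object $X\in(\cH^1)^\heartsuit$ and exact functors $\pi_d:(\cH^d)^\heartsuit\to\cM^d$, with $S_d$-equivariant isomorphisms $\pi_d(X^{\otimes d})\simeq Y^{\otimes d}$ for all $d$.
\end{theorem}

\subsubsection{}
A \textbf{$d$-truncated functor} on a Hopf pair consists of linear functors $\rho:\Proj\cH^e\to\cM^e$ for $e\le d$, with $\rho\unit=\unit$, and natural isomorphisms $\rho(P\otimes P')\simeq\rho P\otimes\rho P'$ in total degree at most $d$. These must satisfy the unit, associativity and symmetry conditions of a symmetric monoidal functor. We say that $\rho$ is \textbf{exact in degree $e$} if $\mathbb{L}\rho:\cH^e\to D^b(\cM^e)$ is t-exact.

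We first extend a truncated functor by one degree. Then we attach generators to make it exact in that degree.

\subsection{Raising the degree}

\begin{lemma}\label{lem:raise}
For $d\ge2$, every $(d-1)$-truncated functor extends to a $d$-truncated functor.
\end{lemma}
\begin{proof}
For homogeneous projectives $P,P',Q,Q'$, call a morphism $P\otimes P'\to Q\otimes Q'$ \emph{crossed} if it is given as a composite
\[
P\otimes P'\xrightarrow{a\otimes a'}(R_{11}\otimes R_{12})\otimes(R_{21}\otimes R_{22})\simeq(R_{11}\otimes R_{21})\otimes(R_{12}\otimes R_{22})\xrightarrow{b\otimes b'}Q\otimes Q'
\]
with homogeneous projectives $R_{ij}$. Morphism complexes between projectives vanish in positive degrees, and $\Delta$ preserves projectives. So $H^0$ of \eqref{eq:mackey} identifies $\Hom(P\otimes P',Q\otimes Q')$ with the coend, over the $R_{ij}$, of the spaces of tensors $a\otimes a'\otimes b\otimes b'$.

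Let $\mathcal I$ be the category of pairs $(P,P')$ of projectives of positive degrees adding up to $d$, with morphism spaces $\Hom(P\otimes P',Q\otimes Q')$. Set $\rho'(P,P')=\rho P\otimes\rho P'$. The constituents $a,a',b,b'$ of a crossed morphism in $\mathcal I$ have degree less than $d$, so we can apply $\rho$ to them. By the coend description, this defines $\rho'$ on morphism spaces.

We check that $\rho'$ respects composition. In a composite of two crossed morphisms, the middle part is a tensor product of two morphisms
\[
R_{1j}\otimes R_{2j}\to Q_j\to R'_{j1}\otimes R'_{j2},\qquad j=1,2,
\]
where $Q_1=Q$ and $Q_2=Q'$. Each has degree less than $d$. Write each as a sum of crossed morphisms, with intermediate objects $U_{ijl}$ between $R_{ij}$ and $R'_{jl}$. The whole composite then becomes a sum of crossed morphisms with intermediate objects $U_{i1l}\otimes U_{i2l}$. This rewriting uses only equalities in degrees less than $d$ and the axioms of a symmetric monoidal category. It therefore remains valid after applying $\rho$, and $\rho'$ is a functor.

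Tensor products $f\otimes f'$, symmetries and associators are crossed morphisms in which some of the $R_{ij}$ are $\unit$. The functor $\rho'$ sends them to the corresponding morphisms in $\cM$.

Define $\rho$ on $\Proj\cH^d$ as the left Kan extension of $\rho'$ along the fully faithful functor $\mathcal I\to\Proj\cH^d$. It exists in $\cM^d$ because $\Proj\cH^d$ has finitely many indecomposables, and it restricts to $\rho'$. By the previous paragraph, the isomorphisms $\rho(P\otimes P')\simeq\rho'(P,P')$ satisfy the required conditions.
\end{proof}

\subsection{Achieving exactness}

\begin{lemma}\label{lem:exact}
Let $\rho$ be a $d$-truncated functor that is exact in degrees less than $d$. After finitely many applications of Proposition~\ref{prop:attach} in degree $d$, it extends to a $d$-truncated functor that is also exact in degree $d$.
\end{lemma}
\begin{proof}
Write $\cK=\cH^d$ and $\pi=\mathbb L\rho$, and let $D^{\ge i}$ refer to the standard t-structure of $D^b(\cM^d)$. The functor $\pi$ is right t-exact. Suppose that it is not t-exact on $\cK$.

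Let $s\ge1$ be minimal with $\pi(\cK^{\ge0})\subset D^{\ge-s}$. It exists by (D3). For $A\in\cK^{\ge0}$ set $\Theta A=H^{-s}\pi A$. This depends only on $H^0A$, and $\Theta$ is left exact on the heart. Let $\mathfrak a\subsetneq\Lambda_d$ be the common annihilator of the modules $\Theta A$.

We attach one generator so that either $s$ decreases, or $s$ is unchanged and $\mathfrak a$ strictly increases. This can happen only finitely often, so the lemma will follow.

\emph{Step 1: the primitive object.}
Choose a two-sided ideal $\mathfrak b\supsetneq\mathfrak a$ such that $\mathfrak b/\mathfrak a$ is a simple bimodule. As a left module, $\mathfrak b/\mathfrak a$ is a multiple of one simple module $U$. Write $\operatorname{soc}_U$ for the $U$-isotypic part of the socle. Then $\mathfrak b$ annihilates $\Theta A/\operatorname{soc}_U\Theta A$ for every $A\in\cK^{\ge0}$.

The left exact functor $\Hom(U,\Theta-)$ on $\cK^\heartsuit$ is corepresented by an object $L$. Thus there is a morphism $\psi:U\to\pi L[-s]$ that induces isomorphisms
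\begin{equation}\label{eq:L}
\Hom(L,A)\;\simeq\;\Hom(U,\Theta A),\qquad A\in\cK^{\ge0}.
\end{equation}

We claim that $L$ is primitive. For $a,b>0$ with $a+b=d$, the functors $\pi\circ m$ and $\pi(-)\otimes\pi(-)$ on $\cH^a\boxtimes\cH^b$ agree on projectives. By (D5) they agree everywhere. For injectives $I\in\cH^a$ and $I'\in\cH^b$, exactness in lower degrees now gives $\Theta(I\otimes I')=0$. By \eqref{eq:L},
\[
\Hom(\Delta L,I\boxtimes I')=\Hom(L,I\otimes I')=0.
\]
Since $\Delta L$ lies in the heart, its component of bidegree $(a,b)$ vanishes.

\emph{Step 2: extending $\pi$.}
Apply Proposition~\ref{prop:attach} to $L$ and $s$, and call the new degree $d$ part $\cK'$. Let $j^*:\cK'\to\cK$ be right adjoint to the inclusion. Then $j^*E=0$, and each $Z\in\cK'$ is functorially the cone of a morphism $V\otimes E\to j^*Z$, for a complex of vector spaces $V$. This morphism factors canonically through $V\otimes L[-s]$. Define $\pi'Z$ as the cone of
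\[
V\otimes U\xrightarrow{\;\psi\;}V\otimes\pi L[-s]\to\pi j^*Z.
\]
Then $\pi'$ extends $\pi$, and it sends $E$ to $U$ and $\phi$ to $\psi$. It is right t-exact, because $\cK'^{\le0}$ is generated by $\cK^{\le0}$ and the $E[i]$ with $i\ge0$.

\emph{Step 3: $\pi'$ sends projectives into $\cM^d$.}
The functor $j^*$ is t-exact, so the projectives of $\cK$ remain projective. By (D3), choose a triangle $C'\to L[-s]\to C''$ in $\cK$, with $C''\in\cK^{\le-1}$ and $C'$ an iterated extension of objects $P[-i]$, $i\ge0$. Let $P_E$ be the fibre of $E\to L[-s]\to C''$.

Then $P_E\in\cK'^{\le0}$. We have $\RHom(P_E,E)=\bk$, and $\RHom(P_E,A)=\RHom(C',A)$ for $A\in\cK$. So $\Hom^i(P_E,\cK'^{\le0})=0$ for $i>0$, and $P_E$ is projective. An object of the heart that is killed by $j^*$ is a multiple of $E$. Hence $P_E$ and the projectives of $\cK$ generate all projectives of $\cK'$ under sums and summands.

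Both $\pi L[-s]$ and $\pi C'$ lie in $D^{\ge0}$, so $\pi C''[-1]$ does too. Thus $\pi'P_E$, which is an extension of $U$ by $\pi C''[-1]$, lies in $D^{\ge0}$. By right t-exactness it lies in $\cM^d$.

By (D5), we have $\pi'=\mathbb L\rho'$ for an extension $\rho'$ of $\rho$. Lower degrees and their tensor products are unchanged, so $\rho'$ is again a $d$-truncated functor.

\emph{Step 4: the improvement.}
For $A\in\cK$, let $j_*A$ be the cone of $\RHom(E,A)\otimes E\to A$. For an injective $I\in\cK$ we have $\RHom(E,I)=\Hom(L,I)[s]$. By \eqref{eq:L}, $\pi'j_*I$ is the cone of a morphism $(\operatorname{soc}_U\Theta I)[s]\to\pi I$ that induces the inclusion on $H^{-s}$. Therefore
\[
\pi'j_*I\in D^{\ge-s}\qquad\text{and}\qquad H^{-s}\pi'j_*I=\Theta I/\operatorname{soc}_U\Theta I.
\]
By (D3), it follows that $\pi'j_*(\cK^{\ge0})\subset D^{\ge-s}$.

Now let $Z\in\cK'^{\ge0}$. There is a triangle $\RHom(E,Z)\otimes E\to Z\to j_*j^*Z$, with $j^*Z\in\cK^{\ge0}$, and $\pi'$ sends its first term into $D^{\ge0}$. Choose a morphism $j^*Z\to I$ to an injective whose cone lies in $\cK^{\ge0}$. As $s\ge1$, we find $\pi'Z\in D^{\ge-s}$ and
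\[
H^{-s}\pi'Z\;\hookrightarrow\;H^{-s}\pi'j_*j^*Z\;\hookrightarrow\;H^{-s}\pi'j_*I.
\]
The last module is annihilated by $\mathfrak b$. This is the required improvement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Start from $(\cR,\cS)$, and let $X\in\cS^1$ be the identity functor. Setting $\rho X=Y$ defines a $1$-truncated functor that is exact in degrees $0$ and $1$. Apply Lemmas~\ref{lem:raise} and~\ref{lem:exact} for $d=2,3,\dots$ in turn.

We obtain a sequence of Hopf pairs in which each $\cH^e$ is eventually constant. The colimit of the categories $\cT$ is rigid, and each instance of the axioms involves only finitely many degrees. So the colimit is a Hopf pair. It carries a symmetric monoidal functor $\rho:\Proj\cH\to\cM$ that is exact in every degree.

Let $\pi_d$ be the restriction of $\mathbb L\rho$ to the heart of $\cH^d$. The object $X^{\otimes d}$ is projective and lies in the heart. Hence $\pi_d(X^{\otimes d})=\rho(X^{\otimes d})\simeq Y^{\otimes d}$, equivariantly.
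\end{proof}

\section{Unentangled representations and polynomial functors}\label{sec:main}

\subsection{Realising representations}

\begin{theorem}\label{thm:realise}
For $d>0$, let $\bA^d\subset\UnEn^d$ be a subcategory closed under direct sums and summands, with finitely many indecomposables. Assume that restriction sends $\bA^{d+1}$ into $\bA^d$. Then there are a tensor category $\cC$ over $\bk$ and $X\in\cC$ with $\bA^d\subset\bB^d_X$ for all $d$.
\end{theorem}
\begin{proof}
Set $\bA^0=\Vecc$, and let $\cM^d$ be the category of linear functors $\bA^d\to\Vecc$. It is the module category of a finite dimensional algebra.

By \S\ref{sec:unen}, restriction sends $\bA^{a+b}$ into the category of direct sums of modules $M'\boxtimes M''$ with $M'\in\bA^a$ and $M''\in\bA^b$. Morphism spaces between exterior products are tensor products. So $F\in\cM^a$ and $G\in\cM^b$ define a functor $F\boxtimes G$ on that category, with value $F(M')\otimes G(M'')$ on $M'\boxtimes M''$. Set
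\[
(F\otimes G)(M):=(F\boxtimes G)\big(\Res^{S_{a+b}}_{S_a\times S_b}M\big).
\]
This is exact in $F$ and in $G$. Transitivity of restriction and the action of block permutations make $\cM$ symmetric monoidal. If $Y\in\cM^1$ is the forgetful functor, then $Y^{\otimes d}(M)=M$, and the braiding acts by the given action of $S_d$ on $M$.

Apply Theorem~\ref{thm:cover} to $(\cM,Y)$, and Theorem~\ref{thm:heart} to the resulting Hopf pair. We obtain $X\in\cH^\heartsuit\subset\cC$. For $M\in\bA^d$, composing $\pi_d$ with evaluation at $M$ gives an exact functor $\omega:(\cH^d)^\heartsuit\to\Vecc$ with $\omega(X^{\otimes d})\simeq M$ as $S_d$-representations.

Let $\Omega:\cC\to\Vecc$ be faithful and exact. On the module category $(\cH^d)^\heartsuit$, the functor $\omega$ is corepresented by a projective module, and $\Omega$ by a projective generator. So $\omega$ is a direct summand of a multiple of $\Omega$. Hence $M$ is a direct summand of a multiple of $\Omega(X^{\otimes d})$.
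\end{proof}

\begin{proof}[Proof of Theorem A]
The conditions in (2) are necessary, since $\bB_X$ is unentangled and each $\bB_X^d$ is generated by a single module. They are sufficient by Theorem~\ref{thm:realise}.

For (1), take $M\in\UnEn^d$. Let $\bA^e$ be generated by $\Res^{S_d}_{S_e}M$ for $e\le d$, and let $\bA^e=0$ for $e>d$. Theorem~\ref{thm:realise} gives a tensor category $\cC_M$ with $M\in\bB^d[\cC_M]$. Thus $\TC=\UnEn$.

Let $M$ run over the isomorphism classes of unentangled modules of all degrees, and let $\cU$ be the directed union of the finite Deligne products of the $\cC_M$. This is a tensor category which receives a tensor functor from each $\cC_M$. So $\bB[\cU]=\UnEn$.
\end{proof}

\begin{example}\label{ex:first}
One attachment already gives a representation that does not occur in $\Ver_p$. Let $p>2$, and apply Proposition~\ref{prop:attach} to $(\cR,\cS)$ with $s=1$ and with $L=X^{(1)}$, the Frobenius twist. In Step~3 above we can take for $C'$ the complex $\Gamma^{p-1}X\otimes X\to\Gamma^pX$ in degrees $0$ and $1$. Then
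\[
\Hom(P_E,X^{\otimes p})\;\simeq\;\bk^p/\bk,
\]
the quotient of the natural permutation module by its invariants. This indecomposable module is neither simple nor projective, so it is not in $\bB^p[\Ver_p]$, by \cite[\S2.4 and \S4.1]{Co}.
\end{example}

\subsection{Polynomial functors}

\begin{proof}[Proof of Theorem B]
By \cite[Theorem~9.1.1(4)]{Co} we have $\Pol^d_{\bk}\simeq\mathrm{mod}(\TC^d)$. By \cite[\S9.3]{Co}, the simple objects are the $D_M$ with $M\in\TC^d$, and the other $D_M$ vanish. By \cite[Theorem~9.1.1(3)]{Co}, we have $\mathrm{SPol}^d_\circ\cC\simeq\cC\boxtimes\Pol^d_{\bk}$ whenever $\bB^d[\cC]=\TC^d$. So (1) and (2) follow from Theorem~A.

For (3), Theorem~\ref{thm:realise} shows that a $d$-discerning object exists if and only if $\UnEn^d$ has finitely many indecomposables. It remains to count these.

If $d<p^2$, a Sylow $p$-subgroup of $S_d$ lies in a Young subgroup whose factors are copies of $S_p$ and $S_1$. An indecomposable unentangled module is therefore a summand of a module induced from an exterior product of indecomposable modules for these factors. As $\bk S_p$ has finite representation type, there are finitely many.

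Now let $d\ge p^2$, and let $H=\langle g,h\rangle\simeq C_p\times C_p$ be a regular subgroup of $S_{p^2}$. For $t\in\bk\setminus\mF_p$, let $V_t=\bk[z]/(z^p)$, with $g$ acting by $1+tz$ and $h$ by $1+z$. These $H$-modules are indecomposable and pairwise non-isomorphic. The element $g^ah^b$ acts by $1+(at+b)z+\cdots$, so $V_t$ is free over every proper subgroup of $H$.

A proper Young subgroup of $S_{p^2}$ meets each conjugate of $H$ in a proper subgroup. By Mackey's theorem, $\Ind_H^{S_{p^2}}V_t$ is projective over every proper Young subgroup, and hence unentangled. Unentangled modules are closed under the induction product \cite[Example~2.3.3(6)]{Co}, so $\Ind_H^{S_d}V_t$ is unentangled as well.

This module has an indecomposable summand whose restriction to $H$ contains $V_t$ as a summand. A given module can play this role for only finitely many $t$. So there are $|\bk|$ indecomposable unentangled modules.
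\end{proof}

\section{Frobenius-exact tensor categories}\label{sec:frob}

By \cite[Theorem~5.3.1]{Co}, if $\cC$ is Frobenius-exact and $\bB^p[\cC]$ consists of $p$-permutation modules, then so does all of $\bB[\cC]$. Signed Young modules are $p$-permutation modules, and $\Young^2=\SYoung^2=\Rep S_2$ when $p=2$. Also $\Young\subset\bB[\cC]$ always holds. Theorem~C therefore follows from the next result.

\begin{theorem}\label{thm:signed}
Let $\bA$ be an inductive system of unentangled $p$-permutation modules with $\bA^p\subset\SYoung^p$. Then $\bA\subset\SYoung$.
\end{theorem}

\subsection{Brauer quotients}

\subsubsection{}
We recall the following from \cite{Br}. Let $M$ be a $p$-permutation module of a finite group $G$, and let $R<G$ be a $p$-subgroup. The Brauer quotient $M(R)$ is a quotient of $M^R$ and a module over $N_G(R)$. If $\Sigma$ is a basis of $M$ permuted by $R$, then $M(R)$ has basis $\Sigma^R$.

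If $M$ is indecomposable, its vertices are the maximal $R$ with $M(R)\ne0$. For a vertex $R$, the module $M(R)$ is indecomposable projective over $N_G(R)/R$, and it determines $M$.

\begin{lemma}\label{lem:orbits}
Let $M$ be an unentangled $p$-permutation module of $S_d$. If $R\le R'$ are $p$-subgroups of $S_d$ with the same orbits, then $\dim M(R)=\dim M(R')$.
\end{lemma}
\begin{proof}
We use induction on $d$, the case $d=1$ being trivial. Suppose first that $R'\le S_a\times S_b$ with $a,b>0$. By \S\ref{sec:unen}, $M$ restricts to a sum of modules $M_1\boxtimes M_2$, with each $M_i$ an unentangled $p$-permutation module. Counting fixed points in a product basis gives
\[
\dim(M_1\boxtimes M_2)(R)=\dim M_1(R_1)\cdot\dim M_2(R_2),
\]
where the $R_i$ are the two projections of $R$. The same holds for $R'$, and the induction hypothesis applies.

Now let $R$ and $R'$ be transitive. Choose a maximal subgroup $R_0'<R'$ that contains a point stabiliser. It is normal of index $p$ and has $p$ orbits. Since $R$ is transitive, $R'=RR'_0$, and $R_0=R\cap R'_0$ has the same orbits as $R_0'$. Let $\Sigma$ be a basis permuted by $R'$. The first case gives $\Sigma^{R_0}=\Sigma^{R'_0}$, and hence $\Sigma^R=\Sigma^{R'}$.
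\end{proof}

\subsection{The proof of Theorem~\ref{thm:signed}}

\begin{proof}
We use induction on $d>1$. Let $M\in\bA^d$ be indecomposable. We first reduce to transitive vertices, as in \cite[\S3.1]{CH}. If the vertex of $M$ is intransitive, then $M$ is a summand of the module induced from its restriction to some $S_a\times S_b$ with $a,b>0$. By \S\ref{sec:unen} and induction, $M$ is then a signed Young module.

Otherwise $d=p^n$, and Lemma~\ref{lem:orbits} shows that the vertex is a Sylow $p$-subgroup $P$. Let $S_d$ act on $\mF_p^n$. We take for $P$ the group of permutations of the form
\[
(x_i)_i\mapsto(x_i+f_i(x_{i+1},\dots,x_n))_i,
\]
with arbitrary functions $f_i$. Its normaliser is $P\rtimes T$, where $T=(\mF_p^\times)^n$ is the group of diagonal matrices. So $M(P)$ is a character $\chi$ of $T$, and $\chi$ determines $M$. For $p=2$ the group $T$ is trivial, so $M$ is the trivial module. Assume now that $p>2$.

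Let $R\le P$ be normalised by $T$. In a basis $\Sigma$ permuted by $P$, the $T$-equivariant map $M^P\to M(R)$ records the coefficients of $\Sigma^R$. Its kernel is thus contained in the kernel of $M^P\to M(P)$. Hence $\chi$ is a subquotient of the $T$-module $M(R)$.

First take for $R$ the group of translations. By Lemma~\ref{lem:orbits}, $M(R)$ is one-dimensional. It is a module over $\mathrm{GL}_n(\mF_p)\subset N_{S_d}(R)$, so $\chi$ is invariant under permuting the coordinates. Therefore $\chi$ is determined by its value on $\tau=\mathrm{diag}(a,1,\dots,1)$, for a generator $a$ of $\mF_p^\times$.

Next take for $R$ the subgroup of $P$ defined by $f_2=\dots=f_n=0$. This is a Sylow subgroup $C_p^{\times p^{n-1}}$ of the Young subgroup $S_p^{\times p^{n-1}}$ that preserves all lines in the first coordinate direction. That Young subgroup also contains $\tau$. Over it, $M$ is a sum of exterior products of indecomposables in $\bA^p$, and each of these is trivial, the sign module, or projective. So $\tau$ acts on $M(R)$ with eigenvalues $\pm1$, and $\chi(\tau)=\pm1$.

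The permutation $\tau$ is a product of $p^{n-1}$ cycles of length $p-1$, so it is odd. The two possible values of $\chi(\tau)$ thus belong to the trivial module and the sign module, and $M$ is one of these.
\end{proof}

\begin{question}
For odd $p$, which unentangled representations appear in Frobenius-exact tensor categories? We do not know whether the module in Example~\ref{ex:first} does.
\end{question}

\end{document}
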